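\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}\newcommand{\fn}{\mathfrak n}
\newcommand{\fP}{\mathfrak P}\newcommand{\fX}{\mathfrak X}
\newcommand{\bn}{\mathbf n}\newcommand{\bm}{\mathbf m}\newcommand{\ba}{\mathbf a}\newcommand{\bw}{\mathbf w}\newcommand{\bx}{\mathbf x}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\diag}{\mathrm{diag}}\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\Nm}{\mathrm N}

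\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Horizontal non-vanishing over every CM extension:\\ the exponent $1/12$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal cohomological representation of $\GL_2$ over a totally real field $F$, and consider its self-dual twists by Hecke characters of a CM extension $K/F$ with fixed conductor and infinity type. Under restrictions on the weight, Burungale and Tian showed that the number of twists with non-zero central value, or central derivative, tends to infinity with the discriminant $D_K$.

We show that this number is $\gg|D_K|^{1/12-\epsilon}$ for every $K$ of large discriminant, in all weights and for both root numbers. The exponent accessible through the best known subconvex bound is $1/64$. The proof needs small split primes, which the recently obtained zero-free half-plane for Hecke $L$-functions supplies. Without that input we still get a positive power of $|D_K|$.
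\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

With rare exceptions, a self-dual $L$-function should vanish at the centre to the least order that its root number allows. This is hard to confirm in a family that is small compared with its conductor. The twists of a Hilbert modular form by the class group characters of one CM field $K$ form such a family: it has about $|D_K|^{1/2}$ members, of conductor about $|D_K|^2$. In weight two, the members with a simple central zero measure the rank of the group generated by the conjugates of a Heegner point.

Let $F$ be a totally real field with ad\`ele ring $\BA$. Let $\pi$ be a unitary cuspidal representation of $\GL_2(\BA)$ with conductor $\fn$ and central character $\omega$. Throughout, $\pi$ is cohomological: its archimedean components are discrete series, with weights of the same parity. Fix an ideal $\fc\subset\cO_F$ and integers $\kappa=(\kappa_w)_{w|\infty}$. For a CM quadratic extension $K/F$, let $\fX_{K,\kappa,\fc}$ be the set of Hecke characters $\chi$ of $K$ such that
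\begin{itemize}
\item[(C1)] $\chi|_{\BA^\times}=\omega^{-1}$;
\item[(C2)] $\chi$ has conductor $\fc\cO_K$, and $\chi_w(z)=z^{\pm\kappa_w}$ on the unit circle for each $w|\infty$.
\end{itemize}
This is the family of \cite{BT} in the unitary normalisation. It is stable under twisting by characters of the relative class group $\Pic_{K/F}$, and each $L(s,\pi,\chi)$ is self-dual. For $\chi_0\in\fX_{K,\kappa,\fc}$ with root number $(-1)^i$, where $i\in\{0,1\}$, put
$$
N(\chi_0)=\#\Big\{\xi\in\widehat{\Pic_{K/F}}\ \Big|\ \ord_{s=1/2}L(s,\pi,\chi_0\xi)=i\Big\}.
$$
This is a lower bound for the number of $\chi\in\fX_{K,\kappa,\fc}$ with $L^{(i)}(1/2,\pi,\chi)\neq0$.

Burungale and Tian conjecture that the latter number is $\gg|D_K|^{1/2-\epsilon}$ (\cite[Conj.~1.1]{BT}). Using the Andr\'e--Oort conjecture, they prove that it tends to infinity, with no rate. For $i=1$ they require $\pi$ to have parallel weight two and to come from an abelian variety, and $\chi_0$ to have finite order. For $i=0$ they require parallel weight two in the totally definite case.

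To state our result, let $\Pi_K$ be the number of primes of $F$ which split in $K$ and have norm between $|D_K|^{1/12}$ and $2|D_K|^{1/12}$. We shall also refer to the following statement.
\begin{itemize}
\item[(ZF)] The $L$-function of a finite order Hecke character of a number field has no zero with $\mathrm{Re}(s)>7/8$.
\end{itemize}
It is contained in the main theorem of Liu \cite{Li}, which builds on \cite{OA} and on the half-plane $\mathrm{Re}(s)>31/32$ of Cureton--Thorner \cite{CT}. These are preprints of 2026, so we keep their use separate. Any fixed zero-free half-plane for the quadratic characters of $F$ would serve equally well.

\begin{thm}\label{main}
Let $F$ be a totally real field, $\pi$ a cuspidal cohomological representation of $\GL_2(\BA)$, and $\epsilon>0$. Let $K/F$ be any CM quadratic extension with $|D_K|$ sufficiently large, and let $\chi_0\in\fX_{K,\kappa,\fc}$ have either root number.

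(1). For an absolute constant $\delta_0>0$,
$$N(\chi_0)\gg |D_K|^{\delta_0}+\Pi_K^2\,|D_K|^{-1/12-\epsilon}.$$

(2). Consequently, by {\rm (ZF)},
$$N(\chi_0)\gg|D_K|^{1/12-\epsilon}.$$
The threshold and the implied constants depend only on $F,\pi,\kappa,\fc$ and $\epsilon$.
\end{thm}

Part (1) relies only on published results. The constants are ineffective, as we use Siegel's theorem. Part (2) has the following consequence for the ring class fields $H_{K,\fc}$.

\begin{cor}\label{rank}
Let $\pi$ have parallel weight two and trivial central character, and let $A/F$ be an abelian variety attached to $\pi$. If $|D_K|$ is large and some $\chi_0\in\fX_{K,0,\fc}$ has root number $-1$, then
$$\mathrm{rank}_\BZ\Big(A(H_{K,\fc})\Big/\sum_{\fc'|\fc,\ \fc'\neq\fc}A(H_{K,\fc'})\Big)\gg|D_K|^{1/12-\epsilon}.$$
\end{cor}

\begin{remark}
(1). The conjectured exponent $1/2$ remains open. The diagonal term in Lemma \ref{kernel} keeps the present method from going beyond $1/6$.

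(2). The assertion on isotypic components of Mordell--Weil and Tate--Shafarevich groups in the second part of the main theorem of \cite{BT} is deduced there, one character at a time, from $L'(1/2,\pi,\chi)\neq0$. It therefore inherits the lower bounds above.
\end{remark}

Power lower bounds over $\BQ$ are due to Michel--Venkatesh \cite{MV1} for central values, to Templier \cite{Te} for derivatives in weight two, and to Templier--Tsimerman \cite{TT} in general weight. The totally definite case of weight two over $F$ is in \cite[\S4.2]{BT}. Each of these arguments divides a first moment by a pointwise bound, so its exponent is the subconvex saving. That saving was $1/1057$ in \cite{Te}, and the current record is $1/64$ (Humphries--Yang \cite{HY}). For elliptic curves over $\BQ$ under the classical Heegner hypothesis, there is also a Diophantine argument \cite[Thm.~3]{MV1}, which reaches $1/10$ given enough small split primes. We claim no improvement in that case. The argument takes place near a cusp of $X_0(N)$, and so does not apply to compact Shimura curves or to definite quaternion algebras.

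Our strategy is to regard $N(\chi_0)$ as an upper bound for a rank. Let $\cM(\fa)$ be the first moment of the family twisted by $\xi(\fa)$. Then the matrix $(\cM(\fP\overline{\fP'}))$, indexed by split primes of norm about $|D_K|^{1/12}$, has rank at most $N(\chi_0)$. We show that its off-diagonal entries are small in mean square, and such a matrix has nearly full rank (cf.\ \cite{Al}).

The entries are sums of Hecke eigenvalues over binary quadratic forms $(a,2b,*)$ with $a$ of norm about $|D_K|^{1/6}$. Following \cite{TT}, we read them as Fourier coefficients of a product $\varphi\bar\theta$ on the metaplectic group (see \cite{VO} for this device over totally real fields). As in Kohnen's work on Siegel modular forms \cite{Ko}, a coefficient is bounded by the norm of the form times the norm of a Poincar\'e series. The main task is to bound the fourth moment over $a$ of each of the two norms.

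For the first norm we unfold $|\theta|^2$, in the spirit of Nelson \cite{Ne}. The second leads to Sali\'e sums, and the average over $a$ plays the part of Iwaniec's average over the level \cite{Iw}, which Assing \cite{As} has adapted to Jacobi forms. The resulting sums of Kloosterman fractions are of the type studied in \cite{DI}. We treat them as sums of a Poincar\'e series over a Hecke orbit, a point of view close to that of Grimmelt--Merikoski \cite{GM}. No period formula is used, which is why the weight and the root number do not matter.

The Kloosterman fractions are treated in \S2, and the sums over quadratic forms in \S3. In \S4 we estimate $\cM(\fa)$, and in \S5 we deduce the results above.

\section*{Notation}

Fix a finite set $S$ of places of $F$ which contains the archimedean places and the divisors of $2\fn\fc$ and of the different, and for which the ring $R$ of $S$-integers is principal. The letter $w$ denotes a place in $S$. The letter $p$ denotes a prime of $R$, with completion $\cO_p$ and residue field of order $q$. Ideals of $R$ are named by generators. Put $\widehat R=\prod_p\cO_p$, $F_S=\prod_wF_w$ and $|x|=\prod_w|x|_w$. Thus $|x|=\#R/xR$ for $0\neq x\in R$.

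Let $\psi=\psi_S\psi^S$ be the standard character of $F\backslash\BA$, and use self-dual measures. The lattice $R\subset F_S$ is self-dual. For $\Sigma\subset S$ and $0\ne v\in R$, put
$$\psi_{\Sigma,v}=\prod_{w\in\Sigma}\psi_w\prod_{p|v}\psi_p.$$

Write $K=F(\sqrt{-d})$ with $d\in R$ squarefree, and put
$$D=|d|\asymp|D_K|,\qquad X=D^{1/6}.$$
Let $a_0$ denote an element of $F_S^\times$ with $|a_0|=X$. Let $\eta$ be the quadratic character of $K/F$, and $\eta(n)$ its value at the ideal $nR$, which is $0$ unless $(n,d)=1$. Let $\lambda(n)$ be the Hecke eigenvalue of $\pi$ at $nR$, taken to be $0$ if $n\notin R$. By Blasius \cite{Bl}, $\pi$ is tempered at every place. In particular $|\lambda(n)|$ is at most the number of divisors of $nR$.

We write $A\lesssim B$ for $A\ll_\epsilon D^{O(\epsilon)}B$, with $\epsilon$ arbitrarily small. For $x\in F_S$ and $y\in F_S^\times$, we write $x\prec y$ if $|x|_w\ll|y|_w$ for all $w$, and $x\approx y$ if also $y\prec x$. The following consequences of the $S$-unit theorem are used freely.
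\begin{itemize}
\item[--] If $|y|\asymp|y'|$, then $y\approx uy'$ for some $u\in R^\times$.
\item[--] The region $x\prec y$ contains $O(|y|)$ non-zero points of $R$, and $O(1+|y|)$ points of any coset of $R$.
\item[--] An ideal of $R$ has $O(1)$ generators $\approx y$, and $\lesssim1$ generators $\prec y$ if $|y|\le D^{O(1)}$.
\end{itemize}
We also use the divisor bound, and the fact that for $|m|\le D^{O(1)}$ there are $\lesssim1$ ideals of norm $D^{O(1)}$ composed of primes dividing $m$.

A \emph{test function} is supported in a fixed compact set, is locally constant at a fixed scale in the non-archimedean variables, and is bounded together with each archimedean derivative. For a given $\epsilon$, only finitely many derivatives enter any estimate. The symbol $\int_{(\sigma)}$ denotes the integral over $\mathrm{Re}(s)=\sigma$ divided by $2\pi\sqrt{-1}$. Finally,
$$\bn(t)=\begin{pmatrix}1&t\\&1\end{pmatrix},\quad \bm(z)=\begin{pmatrix}z&\\&1/z\end{pmatrix},\quad \ba(\nu)=\begin{pmatrix}\nu&\\&1\end{pmatrix},\quad \bw(c)=\begin{pmatrix}&-1/c\\c&\end{pmatrix}.$$

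\section{Kloosterman fractions}

This section proves the large sieve inequality that determines the exponent $1/12$.

\subsection{Smooth sums}
We first treat sums with no arithmetic coefficients. The gain over a direct use of Weil's bound comes from the factor $n$ of the numerator.

\begin{lem}\label{smooth}
Let $m,n,Q\in R$ be non-zero, with $(n,mQ)=1$ and $|n|\ll|Q|$. Let $u_0,v_0\in F_S^\times$ satisfy $|u_0|,|v_0|\gg1$ and $mn\prec Qu_0v_0$, and suppose that $M=|Qu_0v_0|\le D^{O(1)}$. Let $W$ be a test function on
$\prod_{w\in\Sigma}(F_w^\times\times F_w)\times\prod_{w\notin\Sigma}(F_w\times F_w^\times)$. Then
$$
\cK:=\sum_{\substack{u,v\in R\setminus\{0\}\\(Qu,v)=1}}W\Big(\frac u{u_0},\frac v{v_0}\Big)\psi_{\Sigma,v}\Big(\frac{mn}{Quv}\Big)
\lesssim|u_0|+\frac{|(m,Q)|}{|Q|}|v_0|+M^{1/2}+\frac{|(m,Q)|^{1/4}M^{3/4}}{|n|^{1/4}|Q|^{1/2}}.
$$
\end{lem}

\begin{proof}
\emph{Unbalanced ranges.} Suppose that $|u_0|\ge D^\epsilon|v_0|$, and apply Poisson summation to $u$ modulo $v$. The factor at $S$ has frequencies $\prec v_0/(u_0v)$, so the dual sum over $j\in R$ decays rapidly outside $j\prec v_0/u_0$. Only $j=0$ contributes, and it gives a Ramanujan sum. Hence $\cK\lesssim|u_0|\sum_v|(mn,v)|/|v|\lesssim|u_0|$.

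By the product formula, the phase also equals $\psi_{S\setminus\Sigma,Qu}(-mn/Quv)$. If $|v_0|\ge D^\epsilon|Qu_0|$, the same argument applied to $v$ modulo $Qu$ gives the second term of the bound. We may therefore assume that
\begin{equation}\label{bal}
|u_0/v_0|\le D^\epsilon,\qquad|v_0/Qu_0|\le D^\epsilon.
\end{equation}

\emph{A Hecke orbit.} Let $G_n\subset\GL_2(F_S)$ be the set of matrices of determinant $n$. Let $M_n\subset G_n$ consist of those with entries in $R$ and $Q|g_{21}$, and let $\Gamma=\Gamma_0(Q)\subset\SL_2(R)$. On $G_n$ define
$$
f(g)=W\Big(\frac{g_{21}}{Qu_0},\frac{g_{22}}{v_0}\Big)\prod_{w\in\Sigma}\psi_w\Big(\frac{mg_{11}}{g_{21}}\Big)\prod_{w\notin\Sigma}\psi_w\Big(\frac{mg_{12}}{g_{22}}\Big),\qquad
P_f(g)=\sum_{\gamma\in\bn(R)\backslash\Gamma}f(\gamma g).
$$
Note that $f(\bn(t)g)=\psi_S(mt)f(g)$. A row $(Qu,v)$ is the bottom row of an element of $M_n$ exactly when its greatest common divisor $k$ divides $n$. These elements then form one orbit of $\bn(k^{-1}R)$. Since $(m,n)=1$, the sum of $f$ over this orbit modulo $\bn(R)$ vanishes unless $k$ is a unit. If $k$ is a unit and $uv\neq0$, then the identity $g_{11}/Qu-g_{12}/v=n/Quv$ and the product formula for $\psi(mg_{12}/v)$ show that $f(g)$ is the $(u,v)$-term of $\cK$. The coprime rows with $uv=0$ contribute $O(1)$. Therefore
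$$\cK=\sum_{g\in\Gamma\backslash M_n}P_f(g)+O(1).$$

Put $L=Qu_0v_0/n$ and $t_0=\diag(Qu_0,v_0)$. Write $g=\diag(1/L,1)\,g_1t_0$ with $g_1\in\SL_2(F_S)$, and give $G_n$ the Haar measure $dg_1$. As $m\prec L$, the function $f$ is uniformly smooth under right translation of $g_1$, and its right derivatives $f'$ have the same shape as $f$. Apply Sobolev's inequality on a fixed small neighbourhood $U$ of $1\in\SL_2(F_S)$, and then Cauchy--Schwarz on $\Gamma\backslash G_n$. This gives
\begin{equation}\label{CS}
\cK\ll1+C^{1/2}\max_{f'}\|P_{f'}\|_2,
\end{equation}
where $C$ is the number of pairs $(g,g')\in(\Gamma\backslash M_n)\times M_n$ with $t_0g^{-1}g't_0^{-1}\in UU^{-1}$.

\emph{Separation.} For such a pair, $\gamma=ng^{-1}g'$ is integral of determinant $n^2$, so its content $k$ divides $n$. Put $l=n/k$. Then
$$\gamma=k\begin{pmatrix}\alpha&\beta\\Q\beta'&\alpha'\end{pmatrix},\qquad\alpha\approx\alpha'\approx l,\qquad\beta\prec\frac{lv_0}{Qu_0},\qquad\beta'\prec\frac{lu_0}{v_0},$$
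with $\alpha,\alpha',\beta,\beta'\in R$. By \eqref{bal}, there are $\lesssim|l|+|l|^2/|Q|\ll|l|$ choices for $(\beta,\beta')$. The equation $\alpha\alpha'=l^2+Q\beta\beta'$ then leaves $\lesssim1$ choices for $\gamma$. The coset $\Gamma g$ is determined by the row lattice of $g$. This lattice has index $n$ in $R^2$ and lies in $\{\bx\mid\bx\gamma\equiv0\bmod n\}$, which has index $l$. So each $\gamma$ comes from $\lesssim|k|$ pairs, and $C\lesssim|n|$.

\emph{The norm.} Unfold $\|P_f\|_2^2$. The upper triangular elements of $\Gamma$ contribute $O(|L|)$. Those with lower left entry $c\neq0$ contribute the Kloosterman sum $S(m,m;c)$ times $\int_{G_n}f(g)\overline{f(\bw(c)g)}\,dg$. On the support of this integral, the bottom row of $g_1$ and $c/L$ times its top row are bounded. So the integral vanishes unless $c\prec L$, and it is $O(|L/c|)$. Weil's bound $S(m,m;c)\lesssim|(m,c)c|^{1/2}$, summed over the multiples $c$ of $Q$, gives
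$$\|P_f\|_2^2\lesssim|L|\big(1+|(m,Q)|^{1/2}|L|^{1/2}|Q|^{-1}\big).$$
The same holds for each $f'$. Since $|nL|=M$, the lemma follows from \eqref{CS}.
\end{proof}

\subsection{A large sieve inequality}\label{ss:sieve}
We now allow the coefficients that will occur in \S3. Let $d'\in F_S^\times$ satisfy $d\prec d'$ and $D':=|d'|\le D^2$. Suppose that we are given $\Sigma\subset S$ and the following data.
\begin{itemize}
\item[(V)] A function $V$ on $F_S^\times$ supported on $x\prec1$. On each region $x\approx x_1$, it equals a test function of $x/x_1$ times $\min\{|x_1|^{-1/2},(D'/D)^{1/2}\}$.
\item[(H)] For each ideal $eR$ composed of primes dividing $d$, a function $h_e\lesssim|e_0|^{1/2}$ on the units modulo $e/e_0$, where $e_0=(e,d)$.
\end{itemize}
For $a\in R$ prime to $d$, put
\begin{equation}\label{S}
\cS(a)=\sum_{e,v}\ \sum_{\substack{u\in R\setminus\{0\}\\(au,v)=1}}\eta(uv)\,h_e(auv)\,V\Big(\frac{eauv}{d'}\Big)\,\psi_{\Sigma,v}\Big(\frac{-4d}{eauv}\Big).
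\end{equation}
Here $v$ runs over one generator of each non-zero ideal of $R$, and the sum does not depend on this choice.

\begin{prop}\label{sieve}
We have $\displaystyle\sum_{a\approx a_0,\ (a,d)=1}|\cS(a)|^2\lesssim(D'/X)^2$.
\end{prop}

\begin{proof}
At a cost $\lesssim1$ we fix $e$, restrict to $v\approx v_1$, and restrict smoothly to $u\approx u_1$. Put $x_1=ea_0u_1v_1/d'\prec1$. Define $(u_0,v_0)$ to be $(u_1,v_1/x_1)$ at the places in $\Sigma$, and $(u_1/x_1,v_1)$ at the other places of $S$. Then
$$u_1\prec u_0,\qquad v_1\prec v_0,\qquad ea_0u_0v_0=d'.$$

\emph{The case $|ev_0|\ge X$.} Let $\gamma_a$ be complex numbers with $\sum|\gamma_a|^2=1$. We separate $a$ from $uv$ in $V$ by Mellin inversion on $F_S^\times$, at a cost $O(|x_1|^{-1/2})$. We separate them in $h_e$ by multiplicative characters, at a cost $\lesssim|e/e_0|^{1/2}|e_0|^{1/2}=|e|^{1/2}$. There are $\ll|u_1v_1|=|x_1|D'/(|e|X)$ pairs $(u,v)$. By Cauchy--Schwarz,
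$$
\Big|\sum_a\gamma_a\cS(a)\Big|^2\lesssim\frac{D'}X\sup_{|\gamma'_a|=|\gamma_a|}\ \sum_{(eu,v)=1}W\Big(\frac u{u_0},\frac v{v_0}\Big)\Big|\sum_{(a,v)=1}\gamma_a'\,\psi_{\Sigma,v}\Big(\frac{-4d}{eauv}\Big)\Big|^2,
$$
where $W\ge0$ is a majorant of the kind allowed in Lemma \ref{smooth}. By duality, it suffices to bound the last sum by $\lesssim D'/X$.

Expand the square. The diagonal contributes $\ll|u_0v_0|\le D'/X$. For $a\neq a'$, write $4(a-a')=n_0n$, where $n$ is the largest divisor prime to $da$. Then $n$ is also prime to $a'$. The pair $(a,a')$ gives the sum $\cK$ with
$$Q=eaa',\qquad m=dn_0,\qquad M\asymp XD',\qquad|(m,Q)|\le|en_0|,\qquad|n_0|\ll X/|n|.$$
Moreover $|u_0|\le D'/X^2$ and $|v_0|\ll D'/X$. Lemma \ref{smooth} and the inequality $X^6\ll D'$ give
$$\cK\lesssim\frac X{|n|}\Big(\frac{D'}{X^2}+(XD')^{1/2}+\frac{D'^{3/4}}{X^{1/2}}\Big)\ll\frac1{|n|}\cdot\frac{D'}X.$$
For fixed $a$ there are $\lesssim1$ possible ideals $n_0R$, so $\sum_{a'}|n|^{-1}\lesssim1$. Using $2|\gamma_a\gamma_{a'}|\le|\gamma_a|^2+|\gamma_{a'}|^2$, we obtain the required bound.

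\emph{The case $|ev_0|<X$.} Fix $a$ and $v$. For $u$ prime to $d$ we have $\eta(u)=\prod_w\eta_w(u)\prod_{p|d}(\frac up)$, and we absorb the first product into the smooth weight. What remains is periodic in $u$ modulo $c=(d/e_0)ev$. It is a product of three functions with coprime moduli: the Jacobi symbol modulo $d/e_0$, a function $\lesssim|e_0|^{1/2}$ modulo $e$, and a Kloosterman fraction modulo $v$ with numerator prime to $v$. By the bounds of Gauss and Weil, its normalised Fourier coefficients are
$$\lesssim|d/e_0|^{-1/2}|e_0|^{1/2}|v|^{-1/2}.$$
Its mean is zero, because $|e_0|\ll X$ implies that $d/e_0$ is not a unit.

The factor at $S$ is $\ll(D'/D)^{1/2}$ and has frequencies $\prec v_0/(u_1v_1)$. By Poisson summation, the sum over $u$ is
$$\lesssim\Big(\frac{D'}D\Big)^{1/2}|u_1|\cdot\Big|\frac{cv_0}{u_1v_1}\Big|\cdot\frac{|e_0|}{(D|v_1|)^{1/2}}\ll D'^{1/2}|ev_0||v_1|^{-1/2}.$$
Summing over $v$, we get a contribution $\lesssim D'^{1/2}X^{3/2}$ to each $\cS(a)$. This suffices, since $X^4D'\ll(D'/X)^2$.
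\end{proof}

\section{Non-split sums}

This section estimates sums of $\lambda$ over quadratic polynomials, in mean square over the leading coefficient.

\subsection{Setup and main result}
Call a pair $(a,b)\in R^2$ \emph{admissible} if $a$ is squarefree, prime to $d$ and a square in $F_S$, and if $b^2\equiv-d\bmod a$. Every prime dividing $a$ then splits in $K$. Put
$$P_a(x)=ax^2+d/a.$$
Let $d'=\rho^2$ be as in \S\ref{ss:sieve}, with $\rho\in F_S^\times$, and put $\delta=d/d'\prec1$. Let $\phi$ be a test function on $F_S$ such that $t^2+\delta\approx1$ on its support. Define
\begin{equation}\label{E}
E_y(a,b)=\frac{|a|^{1/2}}{|y\rho|}\sum_{x\in b/a+y^{-1}R}\lambda\big(y^2P_a(x)\big)\,\phi\Big(\frac{ax}\rho\Big),\qquad E(a,b)=\sum_y|E_y(a,b)|,
\end{equation}
where the last sum is over the ideals $yR$ prime to $a$ with $|y|^2\ll|a|D^\epsilon$.

\begin{prop}\label{nonsplit}
We have $E(1,0)^2\lesssim X^{-1/2}$. Moreover, summing over admissible pairs,
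$$\sum_{a\approx a_0}\max_bE(a,b)^2\lesssim X^{1/2}.$$
\end{prop}

The proof occupies the rest of the section.

\subsection{Theta products}
We express $E(a,b)$ as a single Fourier coefficient. At each place, let $\Mp$ be Weil's extension of $\SL_2$ by the unit circle, and let $r$ be its representation attached to $\psi(ax^2)$ (\cite{We}). We lift $\bn(t)$, $\bm(z)$ and $\bw(c)$ to $\Mp$ by requiring that
\begin{gather*}
r(\bn(t))\Phi(x)=\psi(atx^2)\Phi(x),\qquad r(\bm(z))\Phi(x)=|z|^{1/2}\Phi(zx),\\
r(\bw(c))\Phi(x)=|2a/c|^{1/2}\int\psi(-2axx'/c)\Phi(x')\,dx',
\end{gather*}
with the local absolute value. For rational parameters, the products of these lifts fix the distribution $\Phi\mapsto\sum_{x\in F}\Phi(x)$, and so give the splitting over $\SL_2(F)$. Write $a=a_1^2$ in $F_S$. Dilation by $a_1$ identifies $\Mp(F_S)$ and these lifts with those for $a=1$.

The preimage of $\SL_2(\widehat R)$ preserves the span of the orthonormal functions $\mathbf 1_\beta=\mathbf 1_{\beta/a+\widehat R}$, for $\beta\in R/aR$. For $p\nmid a$ we lift $\mathbf K_p=\SL_2(\cO_p)$ so that it fixes $\mathbf 1_{\cO_p}$.

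Choose a smooth vector $\varphi\in\pi$ with Whittaker function $W_S\prod_pW_p$, where $W_p$ is spherical and $W_p(1)=1$. By the theory of the Kirillov model, we may arrange that $W_S(\ba(t))=|t|^{1/2}$ for $t\approx1$. Put
$$\Phi_\beta=\bar\phi(a_1\,\cdot)\otimes\mathbf 1_\beta,\qquad\theta(g,\Phi)=\sum_{x\in F}r(g)\Phi(x),\qquad h_\beta(g)=\varphi(g)\overline{\theta(g,\Phi_\beta)}.$$
For a function $h$ on $\SL_2(F)\backslash\Mp(\BA)$, let
$$\cF(h,g)=\int_{F\backslash\BA}h(\bn(t)g)\psi(-dt/a)\,dt.$$
Put $z=a_1/\rho\in F_S^\times$. For $y$ prime to $a$, let $\bm_y$ denote $\bm(y)$ placed at the primes dividing $y$. Multiplying the Fourier expansions of $\varphi$ and $\bar\theta$, and using $z^2P_a(x)=(ax/\rho)^2+\delta$, we find
\begin{equation}\label{coef}
|E_y(a,b)|=|y/z|^{1/2}\,\big|\cF(h_b,\bm(z)\bm_y)\big|.
\end{equation}

We remove $\bm_y$ by means of Shimura's Hecke operators \cite{Sh}. For $p\nmid a$, let $\tau_{p^k}$ be $q^{-k}$ times the operator of the double coset $\mathbf K_p\bm(p^k)\mathbf K_p$, and extend multiplicatively. These operators are self-adjoint, and
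$$\tau_p^2=\tau_{p^2}+1+q^{-1},\qquad\tau_p\tau_{p^k}=\tau_{p^{k+1}}+\tau_{p^{k-1}}\quad(k\ge2).$$
(The middle term that occurs for $\SL_2$ is absent, as one sees by testing on $\mathbf 1_{\cO_p}$, where $\tau_{p^k}$ acts by $(1+q^{-1})q^{k/2}$.) Hence the operators $T_y=\sum_{k^2|y}|k|^{-1}\tau_{y/k^2}$ satisfy $T_yT_{y'}=\sum_{k|(y,y')}T_{yy'/k^2}$.

Let $h$ be $\mathbf K_p$-invariant, let $g_p=1$, and put $c_k(h)=q^k\cF(h,g\,\bm_{p^k})$. As $\ord_p(d)\le1$, we have $c_{-1}=0$. Shimura's formula reads
$$c_k(\tau_ph)=c_{k+1}(h)+c_{k-1}(h)+\mathbf 1_{k=0}\,\eta(p)q^{-1/2}c_0(h)\qquad(k\ge0).$$
Thus $c_k(h)=c_0\big((T_{p^k}-\eta(p)q^{-1/2}T_{p^{k-1}})h\big)$ for $k\geq1$. Inserting this in \eqref{coef} gives
\begin{equation}\label{ET}
E(a,b)=|z|^{-1/2}\cF(\cT h_b,\bm(z)),\qquad\cT=\sum_y\alpha_y|y|^{-1/2}T_y.
\end{equation}
Here $y$ has the same range as in \eqref{E}, and the coefficients $\alpha_y\lesssim1$ depend on $(a,b)$. For each $a$ we fix a $b$ which maximises $E(a,b)$, and we put
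$$\cN(a)=|a|^{-1/2}\sum_\partial\sum_{\beta\in R/aR}\|\cT\partial h_\beta\|_2^2.$$
Here $\partial$ runs over a basis of the archimedean right derivatives up to a large order depending on $\epsilon$.

\subsection{Norms of theta products}
The sum defining $\cT$ is long, and we need its terms to be nearly orthogonal on $h_\beta$.

\begin{lem}\label{norm}
We have $\cN(1)\lesssim1$ and $\sum_{a\approx a_0}\cN(a)^2\lesssim X$.
\end{lem}

\begin{proof}
The first bound is clear, since $|y|\ll D^\epsilon$ in that case. For the second, note that $\partial h_\beta$ is a finite sum of products of the same shape as $h_\beta$, formed with other smooth vectors and test functions which do not depend on $a$. We use nothing else about $W_S$ and $\phi$, so we may omit $\partial$. By the Hecke relations, $\cT^*\cT=\sum_lc_l\tau_l$ with $c_l\lesssim|l|^{-1/2}$, where $l$ is prime to $a$ and $|l|\lesssim X$. Hence
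$$\sum_\beta\|\cT h_\beta\|_2^2\lesssim\sum_l|l|^{1/2}|I_a(l)|,\qquad I_a(l)=\sum_\beta\int_{\SL_2(F)\backslash\SL_2(\BA)}h_\beta(g\bm_l)\overline{h_\beta(g)}\,dg.$$
By Minkowski's inequality, it suffices to prove for each $l$ that
\begin{equation}\label{Ial}
\sum_{a\approx a_0,\ (a,l)=1}|I_a(l)|^2\lesssim X^2|l|^{-3}.
\end{equation}

\emph{Unfolding.} Partial Poisson summation gives
$$\theta(g,\Phi)\overline{\theta(g,\Phi')}=\sum_{\bx\in F^2}A(\bx g),\qquad A(x_1,x_2)=\int_\BA\Phi(x+\tfrac{x_1}2)\overline{\Phi'(x-\tfrac{x_1}2)}\psi(2axx_2)\,dx.$$
Take $\Phi=r(\bm_l)\Phi_\beta$ and $\Phi'=\Phi_\beta$, and sum over $\beta$. Writing $k=\ord_p(l)$, the resulting function is
$$A(\bx)=|a/l|^{1/2}A_0(a_1\bx_S)\prod_p\psi_p(ax_1x_2)\mathbf 1_{p^{-k}\cO_p\times\cO_p}(\bx_p),$$
where $A_0$ is a Schwartz function on $F_S^2$ independent of $a$. By temperedness, the term $\bx=0$ contributes $\lesssim|a|^{1/2}|l|^{-3/2}$ to $I_a(l)$, which is acceptable.

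Let $g_\bx\in\SL_2$ have bottom row $\bx$. The terms $\bx\neq0$ unfold to
\begin{equation}\label{unf}
|a|^{1/2}|l|^{-3/2}\sum_{\nu\in F^\times}B(a\nu)\prod_pJ_p(\nu),
\end{equation}
where
\begin{align*}
B(t)&=|t|^{-1}\int_{F_S^2}\overline{A_0(\bx)}\,|W_S(\ba(t)g_\bx)|^2d\bx,\\
J_p(\nu)&=q^k|\nu|_p^{-1}\int_{p^{-k}\cO_p\times\cO_p}\psi_p(-ax_1x_2)\,W_p(\ba(\nu)g_\bx\bm(p^k))\overline{W_p(\ba(\nu)g_\bx)}\,d\bx.
\end{align*}
By temperedness, $B$ and its derivatives under the operators $t_w\partial/\partial t_w$ are $\ll\prod_w|t|_w^{-\epsilon}(1+|t|_w)^{-N}$ for every $N$.

\emph{The local integrals.} If $g_\bx\in\bn(t)\bm(1/u)\mathbf K_p$, then $|u|_p=\|\bx\|:=\max(|x_1|_p,|x_2|_p)$, and
$$W_p(\ba(\nu)g_\bx)=\psi_p(\nu t)\,\omega_p(u)\,|\nu|_p^{1/2}\|\bx\|^{-1}\lambda\big(p^{\ord_p(\nu/u^2)}\big).$$
In particular $J_p(\nu)=0$ unless $o_p:=\ord_p(\nu)+2k+1\ge1$, and $|J_p(\nu)|\le1$ if $k=0$ and $\nu\in\cO_p^\times$. We split the integral according to $i_1=\ord_p(x_1)+k\ge0$ and $i_2=\ord_p(x_2)\ge0$.

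Suppose that $|i_1-i_2|\ge k$. Then $x_1x_2\in\cO_p$, so the piece does not depend on $a$. It vanishes unless $\ord_p(\nu)\ge2\min(i_1,i_2)$, and it is at most $o_p^2q^{k-|i_1-i_2|}$. These pieces total $O(o_p^3)$.

Suppose that $|i_1-i_2|<k$. Then $\|\bx\|=|x_1|_p$ and $\|\bx\bm(p^k)\|=q^k|x_2|_p$. Choose $g_\bx$ with top row $(0,-1/x_1)$. We may take $t=0$ for $g_\bx$, and $t=-1/(x_1x_2)$ for $g_\bx\bm(p^k)$. With $m=k-i_1-i_2\le k$, the piece therefore equals
$$\underset{j\in\cO_p^\times}{\mathrm{mean}}\ \psi_p\big(-ajp^{-m}-\nu p^m/j\big)$$
times a factor which is independent of $a$ and at most $o_p^2$ in size. At most $o_p^2$ such pieces are non-zero. If $m\le0$, the mean is independent of $a$ and vanishes unless $\nu\in p^{-1}\cO_p$. If $m\ge1$, it vanishes unless $\nu\in p^{-2m}\cO_p$.

\emph{The mean square.} Truncate \eqref{unf} to $|a_0\nu|_w\le D^\epsilon$ for all $w$, and separate $a$ from $\nu$ in $B$ by Mellin inversion. At a cost $\lesssim1$, the sum over $\nu$ is replaced by expressions
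$$Y(a)=\underset{j\in(R/l_1R)^\times}{\mathrm{mean}}\ \sum_{\nu\in(l_1^2l_2)^{-1}R}c(\nu)\prod_{p|l_1}\psi_p\Big(-\frac{aj}{l_1}-\frac{\nu l_1}j\Big).$$
Here $l_1,l_2$ are coprime divisors of $l$, and $c(\nu)\lesssim1$ is independent of $a$ and supported in the truncated range. Apply Parseval's identity first in $a$ and then in $1/j$. This gives
$$\underset{a\bmod l_1}{\mathrm{mean}}\ |Y(a)|^2\lesssim\frac1{|l_1|}\sum_{\mathcal C}\Big|\sum_{\nu\in\mathcal C}c(\nu)\Big|^2,$$
where $\mathcal C$ runs over the $|l_1|$ cosets of $(l_1l_2)^{-1}R$ in $(l_1^2l_2)^{-1}R$. Each coset has $\lesssim1+|l_1l_2|/X\lesssim1$ elements in the range, so the mean is $\lesssim1$. Each class modulo $l_1$ contains $\lesssim X/|l_1|$ elements $a\approx a_0$. Hence $\sum_a|Y(a)|^2\lesssim X$, which proves \eqref{Ial}.
\end{proof}

\subsection{Sali\'e sums}
We next bound the functional $\cF$ by the norm of a Poincar\'e series. Over $\BZ$, the exponential sums that appear are evaluated in \cite{GKZ}.

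\begin{lem}\label{kernel}
Suppose either that $\ell=1$, or that $a=1$ and $\ell\nmid d$ is a prime. Then
$$E(a,b)^2\ll\cN(a)\Big(\frac{|a\ell|}{D'^{1/2}}+\frac{|a\ell|}{D'}\sum_\cS|\cS(a\ell)|\Big),$$
where $\cS$ runs over $O(1)$ sums of the form \eqref{S} whose data do not depend on $a$, $b$ or $\ell$.
\end{lem}

\begin{proof}
We use a parametrix for a power of the Laplacian at the archimedean places (\cite[\S4]{Ar}), and a small open subgroup at the other places of $S$. This writes $\cT h_\beta$ as a finite sum of right convolutions of the functions $\cT\partial h_\beta$ with fixed functions $f_0$ on $\Mp(F_S)$. The $f_0$ are factorisable, compactly supported and as many times differentiable as we wish. Fix one of them, and put $f=f_0*f_0^*$.

Let $H$ be the vector $(\cT\partial h_\beta)_\beta$, restricted to $\Mp(F_S)$. For $\gamma=\gamma_S\gamma^S\in\SL_2(R)$ it satisfies $H(\gamma_Sg)=r(\gamma^S)H(g)$. By strong approximation, its squared norm on $\Gamma_0(\ell)\backslash\SL_2(F_S)$ is $\ll|\ell||a|^{1/2}\cN(a)$. So \eqref{ET} and Cauchy--Schwarz bound $E(a,b)^2$ by $O(1)$ terms
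\begin{equation}\label{EP}
|z|^{-1}|\ell||a|^{1/2}\cN(a)\,\mathcal P,
\end{equation}
where
$$\mathcal P=\iint_{(R\backslash F_S)^2}\sum_{\gamma\in\Gamma_0(\ell)}f\big(\bm(z)^{-1}\bn(s)\gamma_S\bn(t)\bm(z)\big)\,\langle r(\gamma^S)\mathbf 1_b,\mathbf 1_b\rangle\,\psi_S\Big(\frac{d(s+t)}a\Big)ds\,dt.$$
The upper triangular $\gamma$ contribute $O(|z|^2)$. As $|z|^2=|a|/D'$, this gives the first term of the lemma.

Every other $\gamma$ has the form $\bn(j/c)\bw(c)\bn(j'/c)$, with $\ell|c$ and $jj'\equiv1\bmod c$. Put $k=ac$, so that $cz^2=k/d'$. These $\gamma$ contribute
\begin{equation}\label{off}
|z|^3|a|^{-1/2}\sum_{\ell|c,\ c\neq0}\mathcal I(k/d')\prod_pH_p
\end{equation}
to $\mathcal P$, where
\begin{align*}
\mathcal I(x)&=|x|^{1/2}\iint_{F_S^2}f(\bn(s)\bw(x)\bn(t))\,\psi_S(\delta(s+t))\,ds\,dt,\\
H_p&=\sum_{j\in(\cO_p/c)^\times}\iint_{(b/a+\cO_p)^2}\psi_p\Big(\frac{jP_a(x)+j^{-1}P_a(x')-2axx'}c\Big)dx\,dx'.
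\end{align*}

\emph{The places in $S$.} The function $\mathcal I=\prod_w\mathcal I_w$ is independent of $a$ and supported on $x\prec1$. Each $\mathcal I_w$ is uniformly smooth away from $0$. For small $x\in F_w^\times$, use as coordinates the top row $(\alpha,\beta)=(xs,\,xst-1/x)$ of $\bn(s)\bw(x)\bn(t)$. Then $|\alpha|_w\asymp1$, and
$$ds\,dt=|x\alpha|_w^{-1}d\alpha\,d\beta,\qquad s+t=(\alpha+\alpha^{-1})/x+\beta/\alpha.$$
Our lift of the matrix differs from a lift that is smooth in $(\alpha,\beta,x)$ by a Weil index, which depends only on the square class of $x\alpha$. Stationary phase at the non-degenerate critical points $\alpha=\pm1$ gives
$$\mathcal I_w(x)=\sum_\pm\psi_w(\pm2\delta/x)V_w^\pm(x),\qquad V_w^\pm(x)\ll(|x|_w+|\delta|_w)^{-1/2}.$$
For real $w$, the same bound holds for the derivatives of $V_w^\pm$ under $x\partial/\partial x$. For finite $w$, the function $V_w^\pm$ is invariant under a fixed open subgroup of $F_w^\times$. So each product $\prod_wV_w^{\pm}$ satisfies (V). At $x=k/d'$ the phases are $\psi_w(\pm2d/k)$.

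\emph{The primes of $R$.} Completing the square, we get
$$H_p=\psi_p\Big(\frac{2d}k\Big)\sum_{j\in(\cO_p/c)^\times}\psi_p\Big(\frac{d(j-1)^2}{jk}\Big)\int_{(j-1)b/a+\cO_p}\psi_p\Big(\frac{at^2}{jc}\Big)dt.$$
Put $G(u)=\int_{\cO_p}\psi_p(ut^2)dt$ and $n=\ord_p(c)$. If $n=0$, then $H_p=\psi_p(2d/k)$.

Let $n\ge1$ and $p|a$. The integral vanishes unless $j=1+ay$ with $y\in\cO_p$. Such a $j$ is a square, and the substitution $y\mapsto y/\sqrt j$ gives $H_p=\psi_p(2d/k)\,|a/c|_p\,G(ad/c)G(a/c)$. Since $-d$ is a square in $\cO_p^\times$, this again equals $\psi_p(2d/k)$.

Let $n\ge1$ and $p\nmid a$. Then
$$H_p=G(1/k)\sum_{j\in(\cO_p/p^n)^\times}\Big(\frac jp\Big)^n\psi_p\Big(\frac{(j+j^{-1})d}k\Big).$$
If $p\nmid d$, Sali\'e's evaluations (cf.\ \cite[\S12.3]{IK}) give the value $q^nG(d/k)\sum_\pm\psi_p(\pm2d/k)$ for the sum. Hence
$$H_p=\eta(p)^n\sum_\pm\psi_p(\pm2d/k).$$
If $p|d$, the sum is $0$ for $n=1$. For $n\geq2$ it is $q$ times a Kloosterman or Sali\'e sum modulo $p^{n-1}$ with unit arguments. In both cases $|H_p|\le2q^{1/2}$, and $H_p$ depends only on $k/p^n$ modulo $p^{n-1}$.

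\emph{Assembly.} Expand the sums over signs. Let $\Sigma$ be the set of $w$ with a minus sign. Let $v$ be the part of $c$ at the primes with a minus sign, and $e$ the part of $c$ at the primes dividing $d$. Then $k=eauv$ with $(au,v)=1$. Divide each term by $\psi(2d/k)=1$, and set $h_e=\prod_{p|e}\psi_p(-2d/k)H_p$, which satisfies (H). For $\ell=1$, the sum in \eqref{off} becomes $\sum_\Sigma\cS(a)$.

Now let $a=1$ and let $\ell$ be prime. The terms with a plus sign at $\ell$ give $\eta(\ell)\sum_\Sigma\cS(\ell)$. For the remaining terms we exchange the roles of the two signs, and obtain the complex conjugate of an expression of the same shape. The lemma follows from \eqref{EP} and \eqref{off}.
\end{proof}

\subsection{Proof of Proposition \ref{nonsplit}}
Take $\ell=1$ in Lemma \ref{kernel}. Cauchy--Schwarz, Lemma \ref{norm} and Proposition \ref{sieve} give
$$\sum_{a\approx a_0}\max_bE(a,b)^2\lesssim X^{1/2}\big(X^3/D'+1\big)^{1/2}\ll X^{1/2}.$$
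For $a=1$, average Lemma \ref{kernel} over the $\gg X/\log X$ primes $\ell\approx a_0$ not dividing $d$. By Proposition \ref{sieve}, the mean of $|\cS(\ell)|$ is $\lesssim D'X^{-3/2}$. Hence $E(1,0)^2\lesssim XD'^{-1/2}+X^{-1/2}\ll X^{-1/2}$. \qed

\section{Twisted first moments}

This section relates the central values and derivatives to the sums of \S3. We assume that $D$ is large. In particular, the base change $\pi_K$ is cuspidal.

\subsection{Setup}
Let $\chi_0\in\fX_{K,\kappa,\fc}$ have root number $(-1)^i$. Put $U_w=K_w^\times$ if $w$ does not split in $K$, and $U_w=\cO_{K_w}^\times$ if it does. With $U_S=\prod_wU_w$ and $\cO=R[\sqrt{-d}]$, define
$$G=\BA_K^\times/K^\times\BA^\times U_S\widehat\cO^\times.$$
This is a quotient of $\Pic_{K/F}$ with kernel of bounded order. By the Brauer--Siegel theorem, $|G|=D^{1/2+o(1)}$.

The conductor and the root number of $L(s,\pi,\chi_0\xi)$ do not depend on $\xi\in\widehat G$. This follows from the formula for unramified twists of local $\epsilon$-factors. Indeed, at a split place the two components of $\xi$ are mutually inverse and those of $\pi_K\otimes\chi_0$ are mutually dual. At a non-split place in $S$, the character $\xi$ is trivial. At any other non-split place, $\xi^2$ is trivial and $\pi_K\otimes\chi_0$ is unramified.

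Let $A(s,\xi)$ be the product of the inverse local factors $L_w(1/2+s,\pi,\chi_0\xi)^{-1}$ over the split $w\in S$. It has an expansion
$$A(-s,\xi)=\sum_tA_t(s)\xi(t),$$
where $t$ runs over a bounded subset of the free abelian group $K_S^\times/F_S^\times U_S$, and the $A_t$ are bounded in vertical strips. At $s=0$, each local factor is the squared modulus of a polynomial with constant term $1$, evaluated at the value of $\xi$ on a uniformiser. Hence $A_1(0)\ge1$.

Multiply the completed $L$-function at $1/2+s$ by $A(s,\xi)A(-s,\xi)$. The result is an entire function
$$\Lambda^*(s,\xi)=\tfrac12\,\gamma(s)D^sA(-s,\xi)L^S(1/2+s,\pi,\chi_0\xi)=(-1)^i\Lambda^*(-s,\xi).$$
Here $\gamma(s)$ is independent of $\xi$. It is holomorphic for $\mathrm{Re}(s)>-1/2$, decays exponentially in vertical strips uniformly in $K$, and satisfies $|\gamma(0)|\asymp1$. For an ideal $\fa$ of $\cO$, define
$$\cL(\xi)=\Lambda^{*(i)}(0,\xi)=2\int_{(1)}\Lambda^*(s,\xi)\frac{ds}{s^{1+i}},\qquad\cM(\fa)=\frac1{|G|}\sum_{\xi\in\widehat G}\cL(\xi)\xi(\fa).$$
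If $\cL(\xi)\neq0$, then $\xi$ is counted by $N(\chi_0)$. For an admissible pair, let $\fa_{a,b}=aR+(b+\sqrt{-d})R$. This is an ideal of $\cO$ with norm $aR$.

\subsection{Main result}
The untwisted moment is large, while the twisted moments are small in mean square.

\begin{prop}\label{moment}
(1). We have $|\cM(\cO)|=D^{o(1)}$.

(2). Summing over admissible pairs in which $a$ is a product of two primes of norm $\asymp X^{1/2}$, we have
$$\sum_{a\approx a_0}\max_b|\cM(\fa_{a,b})|^2\lesssim X^{1/2}.$$
\end{prop}

\begin{proof}
Let $\fa=\fa_{a,b}$, where $a=1$ or $a$ is as in (2). We have
$$L^S(s,\pi,\chi)=L^S(2s,\eta)\sum_{\fb\subset\cO}\lambda(\Nm\fb)\chi(\fb)|\Nm\fb|^{-s}.$$
The mean of $\xi(\fa\fb)\xi(t)$ over $\widehat G$ is $1$ if $\fa\fb=\beta\cO$ for some $\beta\in K^\times$ whose image in $K_S^\times$ lies in $tF_S^\times U_S$, and $0$ otherwise. Such a $\beta$ is unique modulo $R^\times$. Indeed, if $u=x+y\sqrt{-d}\in\cO^\times$ lies in $F_S^\times U_S$, then $4dy^2/\Nm u=2-u/\bar u-\bar u/u\prec1$, which forces $y=0$ for large $D$.

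For $\beta\in K_S^\times$, put $\Psi_s(\beta)=A_\beta(s)\chi_{0,S}(\beta)^{-1}$. This function is uniformly smooth, is supported in a fixed compact set modulo $F_S^\times$, and transforms under $F_S^\times$ by $\omega_S$. We obtain
\begin{equation}\label{AFE}
\chi_0(\fa)\cM(\fa)=\int_{(1)}\gamma(s)L^S(1+2s,\eta)\,D^s\sum_{\beta\in(\fa\setminus\{0\})/R^\times}\frac{\lambda(\Nm\beta/a)\Psi_s(\beta)}{|\Nm\beta/a|^{1/2+s}}\ \frac{ds}{s^{1+i}}.
\end{equation}

\emph{The terms $\beta\notin F$.} Write $\beta=y(ax+\sqrt{-d})$, where $yR$ is a non-zero ideal of $R$ and $x\in b/a+y^{-1}R$. Then $\Nm\beta/a=y^2P_a(x)$.

Choose $\rho_0\in F_S^\times$ with $\rho_0^2\approx d$. Take a dyadic partition of unity $1=\sum_\rho\Omega_\rho(t/\rho)$ on $F_S$. Here $\rho_w/\rho_{0,w}$ runs over the non-negative powers of $2$, or of the inverse of a uniformiser. The $\Omega_\rho$ are test functions, supported away from $0$ at each place where $\rho_w\neq\rho_{0,w}$. Put
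$$\phi_{\rho,s}(t)=\Omega_\rho(t)\,\Psi_s\big(t+\sqrt{-d}/\rho\big)\,|t^2+d/\rho^2|^{-1/2-s}.$$
On the support of $\Omega_\rho$, the argument of $\Psi_s$ stays in a fixed compact subset of $\prod_w(K_w\setminus\{0\})$. Hence $t^2+d/\rho^2\approx1$ on the support of $\phi_{\rho,s}$, and $\phi_{\rho,s}$ is a test function whose derivatives grow polynomially in $\mathrm{Im}(s)$. The decay of $\gamma(s)$ absorbs this growth. The $(y,\rho)$-part of $D^s\sum_\beta$ in \eqref{AFE} is
$$\omega_S(y\rho)\big(D|a|/|y\rho|^2\big)^sE_y(a,b),$$
where $E_y$ is formed with $\phi_{\rho,s}$. Counting the terms gives $E_y(a,b)\ll|y\rho|^\epsilon|a|^{-1/2}$.

Moving the contour far to the right shows that the parts with $|y\rho|^2>|a|D^{1+\epsilon}$ are negligible. For the others we move it to $\mathrm{Re}(s)=\epsilon$. There remain $\lesssim1$ values of $\rho$, all with $|\rho|\le D$, and we have $|y|^2\ll|a|D^\epsilon$. In case (2), only $\lesssim1$ of these $y$ share a prime with $a$, and they contribute $\lesssim X^{-1/2}$. We apply Proposition \ref{nonsplit} to the rest. Thus the terms $\beta\notin F$ contribute $\lesssim X^{-1/4}$ to $\cM(\cO)$, and $\lesssim X^{1/2}$ to the sum in (2).

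\emph{The terms $\beta\in aR$.} In case (2), moving the contour to $\mathrm{Re}(s)=\epsilon$ bounds these terms by $\lesssim X^{-1/2}$. This proves (2). For $a=1$ they give
$$\int_{(1)}\gamma(s)A_1(s)\frac{L^S(1+2s,\mathrm{Ad}\,\pi)}{\zeta_F^S(2+4s)}L^S(1+2s,\eta)D^s\frac{ds}{s^{1+i}}.$$
Move the contour to $\mathrm{Re}(s)=-1/8$. By subconvexity for Hecke characters (\cite[Thm.~1.1]{MV2}) and the Phragm\'en--Lindel\"of principle, $L^S(1+2s,\eta)\ll|s|^{O(1)}D^{1/8-c}$ on this line, for some $c>0$. So the new integral is $O(D^{-c})$. Since $L(1,\mathrm{Ad}\,\pi)\neq0$, the residue at $s=0$ has absolute value
$$\asymp L(1,\eta)\,\Big|\log D+2\frac{L'}L(1,\eta)+O(1)\Big|^i.$$
Siegel's theorem gives $L(1,\eta)=D^{o(1)}$, and $L'(1,\eta)\lesssim1$.

It remains to bound the last factor from below (cf.\ \cite{Co}). For the completed $L$-function and $\sigma\in\{1,2\}$, we have
$$\tfrac12\log D+\frac{L'}L(\sigma,\eta)+O(1)=\frac{\Lambda'}\Lambda(\sigma,\eta)=\sum_\varrho\mathrm{Re}\frac1{\sigma-\varrho},$$
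summed over the zeros. The terms for $\varrho$ and $1-\bar\varrho$ add up to at least $1/(1+(\mathrm{Im}\,\varrho)^2)$ at $\sigma=1$, and to at most three times this at $\sigma=2$. Hence $(\Lambda'/\Lambda)(1,\eta)\ge\frac16\log D-O(1)$, which proves (1).
\end{proof}

\section{Main results}

We now combine Proposition \ref{moment} with an inequality for the rank of a matrix.

\subsection{Proof of Theorem \ref{main}}
Choose $p_0\in F_S^\times$ with $|p_0|=D^{1/12}$, and take $a_0=p_0^2$. For large $D$, each prime counted by $\Pi_K$ lies outside $S$ and has a generator $p\approx p_0$. The group $F_S^\times/F_S^{\times2}$ is finite, so we can select $n\gg\Pi_K$ of these generators in one square class. Note that $n\ll X^{1/2}$. Choose a prime $\fP_p$ of $\cO$ above each of them, and form the $n\times n$ matrix
\begin{equation}\label{matrix}
\mathbf M=\big(\cM(\fP_p\overline{\fP_{p'}})\big)_{p,p'}=\frac1{|G|}\sum_{\xi\in\widehat G}\cL(\xi)\,\big(\xi(\fP_p)\overline{\xi(\fP_{p'})}\big)_{p,p'}.
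\end{equation}
The matrices on the right have rank one, so $\mathrm{rank}\,\mathbf M\le N(\chi_0)$.

The diagonal entries of $\mathbf M$ equal $\cM(\cO)$. For $p\neq p'$, we have $\fP_p\overline{\fP_{p'}}=\fa_{a,b}$ for an admissible pair with $a=pp'\approx a_0$, and each $a$ arises twice. Proposition \ref{moment} therefore gives
\begin{equation}\label{HS}
|\mathrm{tr}\,\mathbf M|\gg nD^{-\epsilon},\qquad\mathrm{tr}(\mathbf M\mathbf M^*)\lesssim X^{1/2}=D^{1/12}.
\end{equation}
Cauchy--Schwarz for the singular values gives $|\mathrm{tr}\,\mathbf M|^2\le\mathrm{rank}(\mathbf M)\,\mathrm{tr}(\mathbf M\mathbf M^*)$. Hence $N(\chi_0)\gg\Pi_K^2D^{-1/12-\epsilon}$.

Next, \cite[Thm.~1.2]{MV2} gives $L(s,\pi,\chi)\ll|s|^{O(1)}D^{1/2-c}$ on the critical line, for an absolute $c>0$. By the Phragm\'en--Lindel\"of principle and Cauchy's formula, $\cL(\xi)\lesssim D^{1/2-c}$. Since $|G||\cM(\cO)|\le N(\chi_0)\max_\xi|\cL(\xi)|$, Proposition \ref{moment}(1) gives $N(\chi_0)\gg D^{c/2}$. This proves part (1).

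Finally, (ZF) and the explicit formula give $\sum_{|p|\le x}\eta(p)\log|p|\ll x^{7/8}\log^2(xD)$. Together with the prime ideal theorem for $F$, this yields $\Pi_K\gg D^{1/12}/\log D$. Part (2) follows. \qed

\subsection{Proof of Corollary \ref{rank}}
Each $\chi=\chi_0\xi$ counted by $N(\chi_0)$ is a character of $\mathrm{Gal}(H_{K,\fc}/K)$ whose $L$-function has a simple central zero. By the Gross--Zagier formula of Yuan--Zhang--Zhang (\cite[Thm.~1.2]{YZZ}), some Heegner point has non-zero $\chi$-component. So $\chi^{-1}$ occurs in $A(H_{K,\fc})\otimes\BC$. Since its conductor is exactly $\fc\cO_K$, it does not occur in $A(H_{K,\fc'})\otimes\BC$ for any proper divisor $\fc'$ of $\fc$. The rank in question is therefore at least $N(\chi_0)$. \qed

\begin{remark}
For $i=0$ the values $\cL(\xi)$ are non-negative, by Waldspurger's formula (\cite[Ch.~1]{YZZ}). Then \eqref{matrix} gives $\mathrm{tr}(\mathbf M\mathbf M^*)\ge n^2|G|^{-2}\sum_\xi\cL(\xi)^2$. By \eqref{HS} and (ZF),
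$$\sum_{\xi\in\widehat G}L(1/2,\pi,\chi_0\xi)^2\ll|D_K|^{11/12+\epsilon}.$$
In particular $L(1/2,\pi,\chi_0)\ll|D_K|^{1/2-1/24+\epsilon}$. The exponent of non-vanishing is twice this saving.
\end{remark}

\end{document}
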